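\documentclass[12pt, oneside]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[scale=0.8]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Real}{\mathbb R}
\newcommand{\Int}{\mathbb Z}
\newcommand{\Comp}{\mathbb C}
\newcommand{\Cpt}{\mathbb K}
\newcommand{\Kzero}{\mathrm{K}_0}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\M}{\mathrm M}
\newcommand{\Cst}{\mathrm{C}^*}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\rank}{\operatorname{rank}}

\begin{document}

\title[Limits of type I algebras and the shape of ASH algebras]{A simple inductive limit of type I C*-algebras which does not have the shape of an ASH algebra}
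\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A simple separable unital C*-algebra $A$ is constructed as an inductive limit of C*-algebras whose irreducible representations are all finite dimensional. The group $\Kzero(A)$ has an element of order two which is not the image of a torsion element under any homomorphism from a C*-algebra of locally finite nuclear dimension. It follows that $A$ is not shape equivalent, even stably, to any approximately subhomogeneous (ASH) algebra, and that no homomorphism from an ASH algebra to $A\otimes\Cpt$ is an isomorphism on K-theory.
\end{abstract}

\maketitle

\section{Introduction}

The regular simple nuclear C*-algebras are by now well understood. Elliott, Gong, Lin, and Niu showed in \cite{EGLN} that the Jiang-Su stable simple separable unital locally ASH algebras are classified by the Elliott invariant. It has since turned out that every finite, Jiang-Su stable, simple separable unital nuclear C*-algebra satisfying the UCT is ASH (\cite{GLN}, \cite{EGLN2}, \cite{TWW}, \cite{CETWW}). The Toms-Winter conjecture, which delimits the regular algebras, has also been settled (\cite{OpenAI}, \cite{Thiel}, \cite{EHSSTW}).

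Much less is known without regularity. The introduction of \cite{EGLN} records the expectation that a stably finite simple separable unital nuclear C*-algebra should be ASH whether it is regular or not; the absence of counterexamples is also noted in \cite{ENST} and \cite{KT}. There are non-simple stably finite algebras which fail to be ASH (\cite{BD}, \cite{LZ}), but the obstructions used there come from the ideal structure.

One might hope to secure at least a part of this expectation by assuming much more and asking for much less. Assume that the algebra is already an inductive limit of type I algebras, with only finite dimensional irreducible representations. It is then quasidiagonal and strongly amenable (\cite{Johnson}), and it satisfies the UCT. Ask only whether it has the homotopy type, or the shape, of an ASH algebra. Or ask only for an analogue of the CW approximation of a space, namely, a homomorphism from an ASH algebra which is an isomorphism on K-theory.

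It is shown in this paper that all of these questions have a negative answer. A simple unital algebra $A$ of the kind just described is constructed, with a unique tracial state, together with an element $\xi\in\Kzero(A)$ of order two. No homomorphism into $A\otimes\Cpt$ from a C*-algebra of locally finite nuclear dimension takes a torsion element to $\xi$ (Theorem \ref{main}). Here $\Cpt$ denotes the compact operators. Consequently, $A\otimes\Cpt$ is not shape equivalent to any algebra of locally finite nuclear dimension (Corollary \ref{shape}). In particular, $A$ is not ASH.

The obstruction is a matter of matrix size. In a subhomogeneous algebra, a torsion class of $\Kzero$ is carried by a commutative algebra with rationally acyclic spectrum, and the size of the matrices needed depends only on the dimension (Section 2). Suppose, on the other hand, that $P$ and $P'$ are universal projections with $P\oplus P\sim P'\oplus P'$. On any one family of finite dimensional representations, $P$ and $P'$ have the same rational Chern classes. But these identifications cannot be made compatibly with direct sums of representations, even after adding a fixed number of copies of $P$ (Sections 3 and 4). In Section 5 this phenomenon is placed inside a type I algebra, and then inside a simple one.

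Several ideas are borrowed. Section 2 rests on the noncommutative cell complexes of \cite{ENST} and on connective K-theory (\cite{Segal}, \cite{DN}). The inductive system combines the construction of Dadarlat in \cite{Dad-AF} with the line bundles of Villadsen in \cite{Vill}. The use of characteristic classes to force several operators into block diagonal form is in the spirit of \cite{Toms} and \cite{ELN}. The complex of Section 3 is a cobar construction, and the cohomology of representation spaces of all dimensions is treated as one object, as in \cite{KS}. Section 4 uses a form of the acyclicity lemma of \cite{PS}, and a contour pairing familiar from vertex operators (compare \cite{FS}).

\section{Noncommutative cell complexes and an existence theorem}

Recall from \cite{ENST} that a noncommutative cell complex (NCCC) is obtained from a finite dimensional C*-algebra by finitely many pullbacks
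$$B'\oplus_{\M_r(\mathrm C(S^{i-1}))}\M_r(\mathrm C(D^i))$$
along unital homomorphisms $B'\to\M_r(\mathrm C(S^{i-1}))$.

\begin{thm}[Theorem B of \cite{ENST}]\label{cells}
A separable unital subhomogeneous C*-algebra of nuclear dimension at most $d$ is locally approximated by NCCCs with cells of dimension at most $d$.
\end{thm}

For $n\geq 2$, let $Y_n$ be the circle with a disc attached by a map of degree $n$. It is rationally acyclic, and its reduced $\mathrm K^0$-group is $\Int/n\Int$. By general position, one may embed $Y_n$ in the space $\Comp\mathrm P^3$ of rank one projections in $\M_4$ so that the tautological projection $\lambda_n\in\M_4(\mathrm C(Y_n))$ gives a generator $[\lambda_n]-[1]$. One may assume that the base point is $e_0=\mathrm{diag}(1,0,0,0)$. Put $I_n=\mathrm C_0(Y_n\setminus\{e_0\})$.

\begin{defn}
Let $C$ be a unital C*-algebra. A projection in $\M_4(C)$ is said to be \emph{$n$-classical} if it is the image of $\lambda_n$ under a unital homomorphism $\mathrm C(Y_n)\to C$. (This homomorphism is unique.) For a projection $p$ over $C$, denote by $\mathrm{Cl}_{n,k}(p)$ the set of matrices $v$ over $C$ such that $v^*v=p$ and $vv^*$ is an $n$-classical projection in $\M_4(\M_k(C))$.
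\end{defn}

Put $F^k=\mathrm{Hom}(I_n,\M_k)$, the space of $n$-classical projections in $\M_4(\M_k)$, and put $F=\bigcup_kF^k$. These spaces are path connected. The following two facts will be used.
\begin{enumerate}
\item[(F1)] The inclusion $F^k\to F^{k+1}$ is a $2\lfloor k/3\rfloor$-equivalence (Theorem 6.4.2 of \cite{DN}).
\item[(F2)] The natural map $\pi_i(F)\to\KK(I_n,\mathrm C_0(\Real^i))$ is bijective for $i\geq0$. Indeed, it is the map from the reduced connective K-homology of $Y_n$ to its reduced K-homology (\cite{Segal}, Section 3 of \cite{DN}), and $Y_n$ has dimension two.
\end{enumerate}

\begin{lem}[compare \cite{Baird}]\label{acyclic}
Each $F^k$ has the rational \v Cech cohomology of a point.
\end{lem}
\begin{proof}
Let $\mathrm{Fl}_k$ be the manifold of ordered decompositions of $\Comp^k$ into orthogonal lines. The quotient $\mathrm{Fl}_k/S_k$ is rationally acyclic, and hence so is $(\mathrm{Fl}_k\times Y_n^k)/S_k$. The latter space maps onto $F^k$, and the fibres are products of spaces $\mathrm{Fl}_i/S_i$. The Vietoris-Begle theorem applies.
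\end{proof}

\begin{lem}\label{exist-cell}
Let $B$ be an NCCC with cells of dimension at most $d$, and let $k>3d$. If $p$ is a projection over $B$ with $n([p]-k[1])=0$, then $\mathrm{Cl}_{n,k}(p)$ is not empty.
\end{lem}
\begin{proof}
Let us first show that each $\alpha\in\KK(I_n,B)$ is represented by a homomorphism $I_n\to\M_K(B)$ for some $K$. If $B$ is finite dimensional, the group is zero. Let $B$ be obtained from $B'$ by attaching $\M_r(\mathrm C(D^i))$, and let $\psi'$ represent the image of $\alpha$ in $\KK(I_n,B')$. The composition of $\psi'$ with the attaching map has class zero, as this class comes from $\KK(I_n,\mathrm C(D^i))=0$. By (F2), after increasing $K$, the composition extends over the disc. This gives a lift $\psi$ of $\psi'$. The difference $\alpha-[\psi]$ comes from the ideal $\M_r(\mathrm C_0(\Real^i))$, so by (F2) it is represented by a homomorphism, which can be added to $\psi$.

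By the UCT, there is therefore $\psi:I_n\to\M_K(B)$, with $K\geq k$, taking $[\lambda_n]-[1]$ to $[p]-k[1]$. Deform $\psi$ into $\M_k(B)$ one cell at a time. On the finite dimensional algebra one uses connectedness. A homotopy already constructed over $B'$ extends over the next disc, and it ends at a map $(D^i,S^{i-1})\to(F^{Kr},F^{kr})$. By (F1), this map can be compressed into $F^{kr}$ relative to the boundary. One obtains an $n$-classical projection $q\in\M_4(\M_k(B))$ with $[q]=[p]$.

Finally, take a partial isometry from $p\oplus1_L$ to $q\oplus1_L$, for some $L$. On a cell of matrix size $r$, both $p$ and $q$ have rank $kr$, and the pair $(\mathrm U(kr+Lr),\mathrm U(kr))$ is $2kr$-connected. So the same induction deforms the partial isometry to one of the form $v\oplus1_L$.
\end{proof}

Below, the C*-algebra generated by a matrix means the one generated by its entries, and the distance to the empty set is infinite. What matters in the next theorem is that the number of generators depends neither on $w$ nor on $\eps$.

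\begin{thm}\label{exist}
Let $B$ be a separable unital C*-algebra of nuclear dimension at most $d$, let $k>3d$, and let $p\in\M_L(B)$ be a projection with $n([p]-k[1])=0$. For any $w\in\mathbb N$ and $\eps>0$, there are a $4k\times L$ matrix $u$ over $B$ and elements $b_1,\dots,b_{2d+2}\in B$ such that
$$\mathrm{dist}(\sigma(u),\mathrm{Cl}_{n,k}(\sigma(p)))<\eps$$
for every unital representation $\sigma$ of $\Cst(1,p,u,b_1,\dots,b_{2d+2})$ of dimension at most $w$.
\end{thm}
\begin{proof}
Let $J$ be the intersection of the kernels of the representations of $B$ of dimension at most $w$. Then $B/J$ is subhomogeneous, of nuclear dimension at most $d$. By Theorem \ref{cells}, the image $\bar p$ of $p$ is equivalent to a projection over an NCCC contained unitally in $B/J$, with cells of dimension at most $d$, in whose $\Kzero$-group the torsion relation already holds. By Lemma \ref{exist-cell}, there is an element of $\mathrm{Cl}_{n,k}(\bar p)$. Let $u$ be a lift of it. (If $J=B$, take $u=0$.)

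Put $C=\Cst(1,p,u)$, and let $g$ be strictly positive in $C\cap J$. If a unital representation $\sigma$ of $C$ vanishes on $g$, then $\sigma(u)\in\mathrm{Cl}_{n,k}(\sigma(p))$. By compactness, there is $\theta>0$ such that the required inequality holds for every unital representation of $C$ of dimension at most $w$ with $\|\sigma(g)\|<\theta$.

The ideal $J$ has nuclear dimension at most $d$, and has no irreducible representation of dimension at most $w$. By Proposition 3.4 of \cite{WZ}, its approximations can be chosen to pass through algebras all of whose matrix summands have size greater than $w$. Thus there are order zero maps $\phi_i:E_i\to J$, $0\leq i\leq d$, with each $E_i$ such an algebra, and $g$ is within $\theta$ of $\sum_i\phi_i(E_i)$. The algebra $\Cst(\phi_i(E_i))$ is a quotient of the cone over $E_i$. So it has two generators, and it is annihilated by every representation of dimension at most $w$. Take these generators as $b_1,\dots,b_{2d+2}$.
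\end{proof}

\section{Characteristic forms and direct sums}

A \emph{composition} is a sequence $I=(m_1,\dots,m_j)$ of positive integers, possibly empty. Its \emph{length} is $j$ and its \emph{weight} is $|I|=\sum m_i$. The faces $\partial_0I$ and $\partial_jI$ are obtained by deleting the first and the last entry. For $0<i<j$, the face $\partial_iI$ is obtained by replacing $m_i,m_{i+1}$ by their sum.

A \emph{system of spaces} consists of spaces $X_I$ and maps $X_I\to X_{\partial_iI}$ satisfying the simplicial identities. Dually, a \emph{system} $\Omega$ consists of non-negatively graded commutative differential algebras $\Omega_I$ over $\Comp$, with cofaces $\partial^i:\Omega_{\partial_iI}\to\Omega_I$. Systems defined only up to a given weight are allowed. For $\omega\in\Omega_I$ and $\omega'\in\Omega_{I'}$, denote by $\omega\times\omega'\in\Omega_{(I,I')}$ the product of their images under the outer cofaces.

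A system of manifolds gives a system of de Rham algebras. For a closed subset $S$ of a compact manifold, $\Omega(S)$ will mean the germs of smooth forms along $S$. Its cohomology is the \v Cech cohomology of $S$.

\begin{defn}
Let $z$ be a variable of degree two. A \emph{character} of rank $k$ of a system $\Omega$ is a family of closed elements $\chi_m\in\Omega_{(m)}[z]$, of degree $2km$, such that $\partial^1\chi_{m+m'}=\chi_m\times\chi_{m'}$.
\end{defn}

Fix $k$, and define a differential graded algebra $\cK(\Omega)$ as follows. An element of degree $c$ is a family of elements $\mu_I\in\Omega_I[z]$ of degree $c-j+2k|I|$, where $j$ is the length of $I$. For components $\mu,\mu'$ of lengths $j,j'$, with $\mu$ of degree $q$ in $\Omega_I[z]$, put
$$\mu\mu'=(-1)^{qj'}\mu\times\mu',\qquad D\mu=(-1)^jd\mu+\sum_{i=1}^j(-1)^i\partial^i\mu.$$
A character $\chi$ of rank $k$ has degree one and satisfies $D\chi+\chi\chi=0$. Two such characters therefore give a differential
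$$D_{\chi,\chi'}\mu=D\mu+\chi\mu-(-1)^{c}\mu\chi',\qquad c=\deg\mu.$$

\begin{defn}
A \emph{gauge} from $\chi$ to $\chi'$ is an element $\mu\in\cK(\Omega)$ of degree zero with $\mu_\emptyset=1$ and $D_{\chi,\chi'}\mu=0$. If there is one, write $\chi\sim\chi'$.
\end{defn}

Gauges can be multiplied and inverted, so $\sim$ is an equivalence relation. It is preserved by morphisms of systems. It is also preserved when both characters are multiplied, weight by weight, by a third character $\theta$: one multiplies $\mu_I$ by $\theta_{m_1}\times\cdots\times\theta_{m_j}$. On either side of the symbol $\sim$, products of characters are always meant weight by weight.

\begin{lem}\label{transfer}
Let $\Omega\to\Omega'$ be a morphism of systems which, for each $I$, is an isomorphism on cohomology in degrees at most $2k|I|+1$. If two characters of $\Omega$ of rank $k$ become equivalent in $\Omega'$, then they are equivalent.
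\end{lem}
\begin{proof}
Apart from $\pm d$, every term of $D_{\chi,\chi'}$ increases the length and does not decrease the weight. Filter the mapping cone of $\cK(\Omega)\to\cK(\Omega')$ by weight, and then by length. The filtration is complete, and its graded pieces have no cohomology in degree zero. Hence a gauge in $\Omega'$ is cohomologous to the image of a cocycle $\mu$. Elements of degree $-1$ have no component at $\emptyset$, and so $\mu_\emptyset=1$.
\end{proof}

An \emph{additive bundle} on a system of manifolds is a family of bundles $E_m$ over $X_{(m)}$, of rank $km$, with connections. It is equipped with isomorphisms $\partial_1^*E_{m+m'}\cong\partial_2^*E_m\oplus\partial_0^*E_{m'}$ preserving the connections. If $R$ is the curvature, then
$$\chi(E)=\det\Big(z+\frac{\sqrt{-1}}{2\pi}R\Big)$$
is a character. Up to equivalence it does not depend on the connections. Indeed, the segment between two choices gives a character on $X_I\times[0,1]$, and one applies Lemma \ref{transfer} to restriction to $0$. The same holds for germs.

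\begin{defn}\label{def-X}
Fix $N$. Let $X_m$ be the compact manifold of triples $(E,E',v)$, where $E$ and $E'$ are $m$-dimensional subspaces of $\Comp^{mN}$ and $v:E\otimes\Comp^2\to E'\otimes\Comp^2$ is unitary. With direct sums and coordinate projections, the products $X_I=X_{m_1}\times\cdots\times X_{m_j}$ form a system $X^N$. Using the Grassmann connections, put
$$a=\chi(E),\qquad b=\chi(E').$$
\end{defn}

Let us describe an algebraic model of this system. The segment, with parameter $s$, between the two connections on $E\otimes\Comp^2\cong E'\otimes\Comp^2$ has a characteristic polynomial $\Phi$. The triple $(a,b,\Phi)$ has the following properties:
\begin{enumerate}
\item $a$ and $b$ are monic homogeneous polynomials of degree $m$ in $z$, with closed coefficients;
\item $\Phi$ is monic and homogeneous of degree $2m$ in $z$, and its coefficient of $z^{2m-i}$ is closed and is a polynomial of degree at most $2i$ in $s,ds$;
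\item $\Phi|_{s=0}=a^2$ and $\Phi|_{s=1}=b^2$.
\end{enumerate}
Any such triple, over any graded commutative differential algebra, is uniquely of the form
$$b=a+\delta,\qquad\Phi=a^2+d\Big(s\eta+\sum_{r\geq2}(s^r-s)h_r\Big),\qquad d\eta=b^2-a^2.$$
Here $\delta$ has degree less than $m$ in $z$, the odd polynomials $\eta,h_r$ have degree less than $2m$, and $z^{2m-i}$ occurs in $h_r$ only if $r\leq2i$. So there is a universal algebra $\cA_m$ carrying such a triple. It is the free graded commutative algebra on the coefficients of $a-z^m$, $\delta$, $\eta$, $h_r$, and $f_r=dh_r$.

Multiplication of triples gives a coassociative and cocommutative coproduct $\Delta:\cA_{m+m'}\to\cA_m\otimes\cA_{m'}$. The algebras $\cA_I=\cA_{m_1}\otimes\cdots\otimes\cA_{m_j}$ thus form a system $\cA$, with characters $a,b$ and a morphism $\cA\to\Omega(X^N)$. Since $\Phi$ is a character of $\cA\otimes\Comp[s,ds]$, Lemma \ref{transfer} gives
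\begin{equation}\label{square}
a^2\sim b^2\quad\textrm{in }\cA.
\end{equation}

\begin{lem}\label{model}
The map $\cA_I\to\Omega(X_I)$ is an isomorphism on cohomology in a range of degrees which tends to infinity with $N$.
\end{lem}
\begin{proof}
It is enough to consider $I=(m)$. The generators $h_r,f_r$ span an acyclic tensor factor and may be discarded. The manifold $X_m$ is a bundle with fibre $\mathrm U(2m)$ over a product $G$ of two Grassmannians. The coefficients of $\eta$ are Chern-Simons forms. They restrict to exterior generators of the cohomology of the fibre, and their differentials come from $G$. So $\Omega(G)\otimes\Lambda(\eta)\to\Omega(X_m)$ is a quasi-isomorphism. In a range tending to infinity with $N$, the cohomology of $G$ is the polynomial algebra on the coefficients of $a$ and $b$.
\end{proof}

\section{A uniqueness theorem and a non-existence theorem}

Fix $k\geq1$. The aim of this section is to show that $a^k\not\sim a^{k-1}b$. First, the problem will be linearized.

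Grade $\cA_I[z]$ also by the number $\nu$ of odd generators in a monomial. The coproduct preserves $\nu$, as one sees by giving $ds$ the value $-1$, and $d$ lowers $\nu$ by one. So, for the characters considered here, $D_{\chi,\chi'}$ preserves $q+\nu-2k|I|$, where $q$ is the degree in $\cA_I[z]$. The part of a gauge on which this number is zero is again a gauge. In this section, $\cK$ will denote only this part of the complex. Its degree is then
\begin{equation}\label{degree}
c=j-\nu.
\end{equation}

Filter $\cA_I$ by the powers $\mathcal F^p$ of the ideal generated by the coefficients of $\delta,\eta,h_r,f_r$. Denote the associated graded system by $\cG$, and call its new grading the \emph{order}. It has the same generators as $\cA$. With subscripts indicating the two tensor factors, one has
\begin{equation}\label{linear}
d\eta=2a\delta,\qquad\Delta a=a_1a_2,\qquad\Delta\delta=\delta_1a_2+a_1\delta_2,\qquad\Delta\eta=\eta_1a_2^2+a_1^2\eta_2.
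\end{equation}
Denote by $\hat\cK(\cG)$ the complex defined using Laurent series in $z^{-1}$ in place of polynomials in $z$. Monic polynomials are invertible as Laurent series.

Divide $\eta$ by $2a$ with remainder:
$$\eta=2a\eta^\flat+\eta^\natural,\qquad d\eta^\flat=\delta,\qquad d\eta^\natural=0.$$
Let $\cH_m\subseteq\cG_m$ be generated by the coefficients of $a$ and $\eta^\natural$. By \eqref{linear}, $\cH$ is a subsystem. Its differential is zero, and $\cG_m$ is the tensor product of $\cH_m$ with the acyclic algebra generated by $\eta^\flat,\delta,h_r,f_r$. In weight one, write $a=z-x$ and $\eta^\natural=o$, so that $\cH_1=\Comp[x]\otimes\Lambda(o)$.

Let $\dot a$ denote the derivative of $a$. By \eqref{linear} and Lagrange interpolation, the iterated coproduct $\cH_m\to\cH_1^{\otimes m}$ is given by
$$a\mapsto\prod_i(z-x_i),\qquad\eta^\natural\mapsto\sum_i\tilde o_i\prod_{l\neq i}(z-x_l),\qquad\textrm{where }\tilde o_i=\dot a(x_i)o_i.$$
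Solomon's theorem (\cite{Solomon}) says that the symmetric polynomial differential forms on $\Comp^m$ are the polynomial forms in the elementary symmetric functions. Reading $\tilde o_i$ as $dx_i$, one obtains
\begin{equation}\label{solomon}
\cH_m\cong(\Comp[x_1,\dots,x_m]\otimes\Lambda(\tilde o_1,\dots,\tilde o_m))^{S_m}.
\end{equation}

\begin{thm}\label{unique}
Let $\chi=a^k$ and $p\geq1$. In both $\cK(\cG)$ and $\hat\cK(\cG)$, every $D_{\chi,\chi}$-cocycle of degree zero and order $p$ is a coboundary.
\end{thm}
\begin{proof}
As in Lemma \ref{transfer}, one may replace $\cG$ by $\cH$. There the order equals $\nu$. By \eqref{degree}, it is enough to show that the part of order $p$ has no cohomology in length $j\leq p$.

Regard a composition as a sequence of blocks $M_1,\dots,M_j$ of variables. Consider the following complex $\mathcal L$, graded by length. A cochain $f$ assigns a polynomial $f(M_1,\dots,M_j)$, in $z$ and these variables, to each sequence of blocks in which $p$ distinct variables have been marked $y_1,\dots,y_p$. It is required to be symmetric in the unmarked variables of each block, and to be divisible by
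\begin{equation}\label{divisible}
\prod_{\alpha=1}^p\ \prod_{x}(y_\alpha-x),
\end{equation}
where $x$ runs over the other variables in the block of $y_\alpha$. Put $\chi(M)=\prod_{x\in M}(z-x)^k$. The differential is
\begin{align*}
(\partial f)(M_1,\dots,M_{j+1})={}&\chi(M_1)f(M_2,\dots,M_{j+1})+\sum_{i=1}^j(-1)^if(\dots,M_i\cup M_{i+1},\dots)\\
&+(-1)^{j+1}f(M_1,\dots,M_j)\chi(M_{j+1}),
\end{align*}
where an outer term is omitted if the deleted block contains a marked variable.

Take the coefficients of the monomials $o_{i_1}\cdots o_{i_p}$ in \eqref{solomon}. This identifies the complex in question with a homogeneous part of the subcomplex of $\mathcal L$ which is alternating in the marks. It is a direct summand, so it is enough to consider $\mathcal L$.

For each mark $\alpha$, with $y_\alpha\in M_l$, put
$$(\kappa_\alpha f)(M_1,\dots,M_j)=\sum_{i=0}^{l-1}(-1)^if(M_1,\dots,M_i,\{x\},M_{i+1},\dots,M_j)\big|_{x=y_\alpha},$$
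where $x$ is a new unmarked variable. In $\partial\kappa_\alpha f+\kappa_\alpha\partial f$, all terms cancel in pairs except
$$(z-y_\alpha)^kf(M_1,\dots,M_j)-f(M_1,\dots,M_l\cup\{x\},\dots,M_j)\big|_{x=y_\alpha}.$$
The second term is zero by \eqref{divisible}. So multiplication by $u_\alpha=(z-y_\alpha)^k$ is null homotopic, by a homotopy which is linear over $\Comp[z,y_1,\dots,y_p]$.

In the Laurent case $u_1$ is invertible, and the complex is acyclic. In the polynomial case, the terms of $\mathcal L$ are products of free $\Comp[z,y_1,\dots,y_p]$-modules, and $u_1,\dots,u_p$ is a regular sequence on them. Put $\mathcal L_\alpha=\mathcal L/(u_1,\dots,u_\alpha)\mathcal L$. Since $u_\alpha$ is injective on $\mathcal L_{\alpha-1}$ and is zero on its cohomology, the connecting map $\mathrm H^{j-1}(\mathcal L_\alpha)\to\mathrm H^j(\mathcal L_{\alpha-1})$ is surjective. Hence $\mathrm H^j(\mathcal L)$ is a quotient of $\mathrm H^{j-p}(\mathcal L_p)$. This is zero for $j\leq p$, because a marked sequence has at least one block.
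\end{proof}

\begin{lem}\label{interpolate}
Suppose that $a^k\sim a^{k-1}b$ in $\cA$. Put $\chi=a^k$ and $\bar\chi=\sum_{i=0}^ka^{k-i}\delta^i/i!$. Then there is $\bar\mu\in\cK(\cG)$ of degree zero, with part of order zero equal to $1$, such that $D_{\chi,\bar\chi}\bar\mu=0$ modulo terms of order greater than $k$.
\end{lem}
\begin{proof}
Put $\chi_{[n]}=a^{k-n}b^n$ for $0\leq n\leq k$. By the hypothesis and \eqref{square}, there is a gauge $\mu_{[n]}$ from $\chi$ to each $\chi_{[n]}$. That is,
\begin{equation}\label{gauge-eq}
D_{\chi,\chi}\mu_{[n]}=\mu_{[n]}(\chi_{[n]}-\chi).
\end{equation}
Write the Newton expansions
$$\mu_{[n]}=\sum_{i=0}^k\binom ni\mu^{(i)},\qquad\chi_{[n]}=\sum_{i=0}^k\binom ni\chi^{(i)},\qquad\chi^{(i)}=a^{k-i}\delta^i.$$
Let us arrange, by induction on $p\leq k$, that $\mu^{(i)}\in\mathcal F^{\min\{i,p\}}$ for all $i$. There are no odd generators modulo $\mathcal F^1$, so $\mu_{[n]}\equiv1$ there by \eqref{degree}. This is the case $p=1$.

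Assume the case $p$. Modulo $\mathcal F^{p+1}$, only the products $\mu^{(i)}\chi^{(i')}$ with $i'\geq1$ and $i+i'\leq p$ contribute to the right side of \eqref{gauge-eq}. So this side is a polynomial in $n$ of degree at most $p$. It follows that $D_{\chi,\chi}\mu^{(i)}\in\mathcal F^{p+1}$ for $i>p$. By Theorem \ref{unique}, for these $i$ one has $\mu^{(i)}\equiv D_{\chi,\chi}\sigma^{(i)}$ modulo $\mathcal F^{p+1}$, with $\sigma^{(i)}\in\mathcal F^p$. Subtract
$$D_{\chi,\chi_{[n]}}\sum_{i>p}\binom ni\sigma^{(i)}$$
from $\mu_{[n]}$. The results are gauges which satisfy the case $p+1$.

Now $\mu^{(i)}\in\mathcal F^i$ for all $i$. The $p$-th Newton coefficient of \eqref{gauge-eq} gives
$$D_{\chi,\chi}\mu^{(p)}\equiv\sum_{i<p}\binom pi\mu^{(i)}\chi^{(p-i)}\pmod{\mathcal F^{p+1}},\qquad p\leq k.$$
Let $\bar\mu$ be the sum of the classes of $\mu^{(i)}/i!$ in $\mathcal F^i/\mathcal F^{i+1}$.
\end{proof}

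Next, let us construct a functional which will rule out $\bar\mu$. The direct sum $\mathrm T(\cG)=\bigoplus_I\cG_I$, with the product and the differential $D$ of Section 3, is the tensor algebra on $\bigoplus_m\cG_m$. Write $[\omega]$ for the generator given by $\omega\in\cG_m$. Then
\begin{equation}\label{cobar}
D[\omega]=-[d\omega]-\sum(-1)^{\deg\omega'}[\omega'][\omega''],
\end{equation}
where $\sum\omega'\otimes\omega''$ is the sum of the coproducts of $\omega$ into two positive weights.

Choose decompositions $\cG_m=\cH_m\oplus C_m\oplus dC_m$, homogeneous for all the gradings, with $d$ injective on $C_m$. By \eqref{cobar} and induction on the weight, $\mathrm T(\cG)$ is freely generated by the spaces $[\cH_m]$, $[C_m]$, and $D[C_m]$. Sending the last two to zero gives a retraction $\mathrm T(\cG)\to\mathrm T(\cH)$ of differential algebras. It preserves the weight, the order, and the numbers $q+\nu$ and $j-\nu$.

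Let $\mathcal P=\bigoplus_m\Comp[x_1,\dots,x_m]$ be the tensor algebra on $\Comp[x]$. Compose the retraction with the homomorphism which sends $[f(x)o]$ to $f$, and which kills the even generators of weight one and all generators of higher weight. One obtains an algebra homomorphism
$$\Theta:\mathrm T(\cG)\to\mathcal P.$$
It has the following two properties.
\begin{enumerate}
\item[(T1)] If $\omega\in\cG_m$ is homogeneous, then $\Theta[\omega]=0$ unless $\omega$ has order $m$ and $\nu=1$.
\item[(T2)] The image of $\Theta D$ lies in the ideal generated by the polynomials $(x_1-x_2)^3f(x_1,x_2)$, with $f$ symmetric.
\end{enumerate}
The first follows from the gradings. For the second, note that $\Theta D[\omega]$, with $\omega\in\cH_m$, can be non-zero only in weight two and order two, and use \eqref{solomon}.

Let $g$ be a symmetric holomorphic function on the $m$-th power of an annulus centred at zero. For $f\in\Comp[x_1,\dots,x_m]$, put
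$$\langle f,g\rangle=\oint\cdots\oint\frac{fg}{\prod_{i<l}(x_i-x_l)^2}\,dx_1\cdots dx_m.$$
The contours are circles in the annulus with $|x_1|<\cdots<|x_m|$, and each integral is divided by $2\pi\sqrt{-1}$. The pairing vanishes on the ideal in (T2). Indeed, that ideal is spanned by elements for which the integrand is antisymmetric in two consecutive variables and has no pole where they coincide. The two circles can then be made equal.

In the next lemma the polynomials $a,\delta,\eta$ are written in a variable $t$, and $\Res$ denotes the coefficient of $t^{-1}$ in the expansion at infinity.

\begin{lem}\label{residue}
Let $\varphi$ be a polynomial in $t$ and the coefficients of $a$, and put
$$\omega_m(\varphi)=\Res\frac{\varphi\,\eta\,\delta^{m-1}}{a}\in\cG_m.$$
Denote by $\tilde\varphi(y)$ the value of $\varphi$ when $t$ and all the roots of $a$ are equal to $y$. Then
$$\langle\Theta[\omega_m(\varphi)],g\rangle=c_m\oint\tilde\varphi(y)g(y,\dots,y)\,dy,$$
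where $c_m\neq0$ depends only on $m$.
\end{lem}
\begin{proof}
One has $\omega_1(\varphi)=\tilde\varphi(x)o$, so $c_1=1$. Let $m\geq2$, and put
$$\beta=\Res\frac{\varphi\,\eta\,\eta^\flat\delta^{m-2}}{a}.$$
Since $d\eta$ is divisible by $a$, one has $d\beta=-\omega_m(\varphi)$. By \eqref{cobar} and (T2), the element $[\omega_m(\varphi)]$ may be replaced in the pairing by the sum of the coproducts of $\beta$. By (T1), only the terms with one odd generator in each tensor factor matter.

Denote the polynomial part of a Laurent series by $(\cdot)_+$. By \eqref{linear}, those terms are
$$\Res\Big(\varphi\,\frac{\eta_1a_2}{a_1}\Big(\frac{\eta_2a_1}{2a_2}\Big)_+(\delta_1a_2+a_1\delta_2)^{m-2}\Big)$$
and the same expression with the subscripts interchanged. In the displayed term the numerator may be reduced modulo $a_1$, so the last factor becomes $(\delta_1a_2)^{m-2}$. The term then has orders $(m-1,1)$, and by (T1) only the weights $(m-1,1)$ contribute. In that case $a_2=t-x$, and
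$$a_2\Big(\frac{\eta_2a_1}{2a_2}\Big)_+\equiv-\frac12a_1(x)\,o\pmod{a_1}.$$
So the term equals
$$-\frac12\omega_{m-1}(\psi_x)\otimes o,\qquad\textrm{where }\psi_x=\varphi\,a_1(x)(t-x)^{m-2}.$$
Both factors are odd, so the interchanged term is $+\frac12\,o\otimes\omega_{m-1}(\psi_x)$.

Pair these two terms with $g$, and integrate first in the $m-1$ variables other than $x$. The inductive hypothesis applies to the function $g/\prod_i(x_i-x)^2$, on a smaller annulus. In both terms the remaining integrand is a common non-zero constant times
$$\varphi\,\frac{(x-y)^{m-1}(y-x)^{m-2}}{(x-y)^{2(m-1)}}\,g(y,\dots,y,x)=(-1)^m\frac{\varphi\,g(y,\dots,y,x)}{x-y},$$
where $\varphi$ is evaluated at $t=y$ and at the roots $y,\dots,y,x$. In one term $|x|>|y|$, in the other $|x|<|y|$, and the signs are opposite. The sum is given by the residue at $x=y$. This proves the formula, with $c_m=\pm c_{m-1}/2$.
\end{proof}

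\begin{thm}\label{nonexist}
For every $k\geq1$, one has $a^k\not\sim a^{k-1}b$ in $\cA$.
\end{thm}
\begin{proof}
Suppose otherwise, and take $\chi,\bar\chi,\bar\mu$ from Lemma \ref{interpolate}. Let us compare $\bar\mu$ with an explicit gauge having Laurent coefficients. By \eqref{linear}, the series
$$\gamma=\delta/a\quad\textrm{and}\quad\vartheta=\eta/(2a^2)$$
are primitive for the coproduct, and $d\vartheta=\gamma$. So $\chi(s)=a^ke^{s\gamma}$ is a character. Let $\Xi(s)\in\hat\cK(\cG)$ be the element of length one with components $a^k\vartheta e^{s\gamma}$. By \eqref{cobar},
$$D\Xi(s)+\chi(s)\Xi(s)-\Xi(s)\chi(s)=-\frac{d}{ds}\chi(s).$$
Solve the equation $\frac d{ds}\zeta=-\zeta\Xi$, $\zeta(0)=1$, weight by weight. Then $R(s)=D_{\chi,\chi(s)}\zeta(s)$ satisfies $\frac d{ds}R=-R\,\Xi$ and $R(0)=0$, so it is zero.

Now work modulo terms of order greater than $k$. One has $\chi(1)=\bar\chi$. So $\zeta(1)-\bar\mu$ is a $D_{\chi,\bar\chi}$-cocycle of degree zero, with no part of order zero. Applying Theorem \ref{unique} in the orders $1,\dots,k$ successively, one sees that it is a coboundary.

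Apply $\Theta$ to the coefficient of $z^{-1}$ in weight $k$, and pair the result with $g=\sum_{i=1}^kx_i^{-1}$. This linear functional sees only terms of order $k$. It vanishes on coboundaries, by (T2) and because $\Theta(\chi)=\Theta(\bar\chi)=0$. It vanishes on $\bar\mu$, which is polynomial in $z$. So it vanishes on $\zeta(1)$.

On the other hand, $\zeta(1)$ is a combination of products of the elements
$$[a^k\vartheta\gamma^{i-1}]=\tfrac12[a^{k-i-1}\eta\delta^{i-1}],\qquad i\geq1.$$
Such an element has order $i$, and is polynomial in $z$ if $i<k$. So in order $k$ the only term which is not polynomial is the term of length one, $-[\eta\delta^{k-1}/a]/(2\cdot k!)$. By Lemma \ref{residue}, the value of the functional on $\zeta(1)$ is $-kc_k/(2\cdot k!)\neq0$, a contradiction.
\end{proof}

\begin{cor}\label{finite}
For each $k$ there are $m(k)$ and $N(k)$ such that, on the system $X^{N(k)}$ restricted to weights at most $m(k)$, one has $a^{k'}\not\sim a^{k'-1}b$ for all $1\leq k'\leq k$.
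\end{cor}
\begin{proof}
On multiplying by $a^{k-k'}$, it is enough to consider $k'=k$. The gauges in $\cA$ up to a given weight form a finite dimensional affine space. If none of these spaces were empty, their inverse limit would not be empty, contrary to Theorem \ref{nonexist}. This gives $m(k)$, and Lemmas \ref{transfer} and \ref{model} give $N(k)$.
\end{proof}

\section{An inductive limit of type I algebras}

Let $U$ be the full unital free product of two copies of $\M_2$, and let $P$ and $P'$ be the first diagonal matrix units of the two copies. Then $2[P]=[1]=2[P']$.

The algebra $U$ acts on the bundle $V=E\otimes\Comp^2$ of Definition \ref{def-X}. The first copy acts on $\Comp^2$, and the second acts in the same way on $E'\otimes\Comp^2$, through $v$. The action respects direct sums, and the ranges of $P$ and $P'$ are isomorphic to $E$ and $E'$. The elements which act smoothly form a dense subalgebra, closed under holomorphic functional calculus. All projections and partial isometries over $U$ will be chosen over this subalgebra.

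Dadarlat and Loring showed in \cite{DL} that, for a finite connected CW complex $Y$ and a separable C*-algebra $B$, each element of $\KK(\mathrm C_0(Y\setminus\mathrm{pt}),B)$ is represented by an asymptotic morphism $\mathrm C_0(Y\setminus\mathrm{pt})\to B\otimes\Cpt$. By the UCT, there is thus an asymptotic morphism $I_2\to U\otimes\Cpt$ taking $[\lambda_2]-[1]$ to $[P']-[P]$.

Restrict it to large integer times, cut down to sufficiently large matrix corners, and adjoin units. One obtains integers $C_j$ and projections $e_j\in\M_4(\M_{C_j}(U))$, $j\geq1$, with the following two properties. The sequence $(e_j)$ is $2$-classical modulo sequences tending to zero, and, for suitable integers $K_j$,
\begin{equation}\label{equiv}
P\oplus e_j\oplus1_{K_j}\ \textrm{ is equivalent to }\ P'\oplus1_{C_j+K_j}.
\end{equation}
Put
$$k_j=2(jC_j+K_j)+1.$$
Let $U_j$ be the quotient of $U$ by the intersection of the kernels of its representations of dimension at most $2m(k_j)$.

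\begin{defn}
Let $e$ be the image of $(e_j)$ in $\M_4(\prod_j\M_{C_j}(U_j))$. Denote by $A_0$ the sub-C*-algebra of $\prod_j\M_{C_j}(U_j)$ generated by the unit, the ideal $\bigoplus_j\M_{C_j}(U_j)$, and the entries of $e$.
\end{defn}

The quotient of $A_0$ by this ideal is a quotient of $\mathrm C(Y_2)$. So every irreducible representation of $A_0$ is finite dimensional. Moreover,
\begin{equation}\label{two}
2([e]-[1])=0\quad\textrm{in }\Kzero(A_0).
\end{equation}
Indeed, an equivalence between $\lambda_2\oplus\lambda_2$ and $1\oplus1$ lifts to an equivalence outside finitely many direct summands, and on those summands one uses \eqref{equiv}.

Suppose that $A_{l-1}$ has been defined. Choose a unital representation $\pi_l:A_{l-1}\to\M_{r_l}$, and then an integer $d_l$. Let $L_l$ be the hyperplane bundle over $Z_l=\Comp\mathrm P^{d_l}$, and put
$$A_l=A_{l-1}\otimes\Gamma\big(\mathrm{End}(\Comp\oplus(\Comp^{r_l}\otimes L_l))\big).$$
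Embed $A_{l-1}$ unitally in $A_l$ by
$$x\mapsto x\otimes(1\oplus0)+1\otimes(0\oplus(\pi_l(x)\otimes1_{L_l})).$$
All irreducible representations of $A_l$ are finite dimensional. So one may choose $\pi_l$ to preserve at least half of the norm of each of the first $l$ terms of fixed dense sequences in $A_0,\dots,A_{l-1}$.

To specify $d_l$, some notation is needed. For $t\geq1$, put
$$R_t=(1+r_1)\cdots(1+r_t),\qquad j=j(t)=tR_t.$$
Let $X$ be the system $X^{N(k_j)}$ restricted to weights at most $m(k_j)$. Evaluation at base points of $Z_1,\dots,Z_t$, followed by the $j$-th coordinate of $A_0$, maps $A_t$ onto $\M_{R_tC_j}(U_j)$. So $A_t$ acts on the first of the additive bundles
$$W^t=V\otimes\Comp^{R_tC_j},\qquad W^l=W^{l-1}\oplus(W^{l-1}\otimes\Comp^{r_l}\otimes L_l),\quad l>t.$$
Likewise $A_l$ acts on $W^l$, which is a bundle over $X_I\times Z_{t+1}\times\cdots\times Z_l$. (Over $X_I$ one takes the direct sum over the entries of $I$.) Choose $d_l\geq1$ so that
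\begin{equation}\label{large}
d_l\geq2^{m(k_{j(t)})}\Big(t\,r_l(\rank W^{l-1})^2+\dim_\Real(X_I\times Z_{t+1}\times\cdots\times Z_{l-1})\Big)
\end{equation}
for all $1\leq t<l$ and all $I$ of weight at most $m(k_{j(t)})$. These are finitely many conditions, and they involve only data chosen before $d_l$.

\begin{defn}
Put $A=\varinjlim A_l$ and $\xi=[e]-[1]\in\Kzero(A)$.
\end{defn}

\begin{lem}
The C*-algebra $A$ is simple and has a unique tracial state.
\end{lem}
\begin{proof}
If $x\in A_i$ is positive and non-zero, then $\pi_l(x)\neq0$ for some $l>i$. The image of $x$ in $A_l$ then dominates the full element $1\otimes(0\oplus(\pi_l(x)\otimes1))$. So $A$ is simple.

Each $A_l$ has a tracial state, and hence so does $A$. A tracial state of $A_l$ restricts on $A_{l-1}$ to $(\tau+r_l\,\mathrm{tr}\circ\pi_l)/(1+r_l)$, for some tracial state $\tau$. By iteration, the restrictions to $A_i$ of two tracial states of $A_l$ differ by at most $2^{1+i-l}$ in norm.
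\end{proof}

Put $A_\infty=\ell^\infty(A)/\mathrm c_0(A)$, and regard $A$ as a subalgebra. Denote by $e^{(k)}\in\M_4(\M_k(A))$ the direct sum of $e$ and $k-1$ copies of $e_0$. Its class is $k[1]+\xi$.

\begin{thm}\label{obstruction}
For each $t\geq2$ there are $w\in\mathbb N$ and $\eps>0$ with the following property. Let $1\leq k\leq t$ and $2\leq n\leq t$. Let $y_1,\dots,y_t\in A_\infty$ be self-adjoint, and let $u\in\M_{4k}(A_\infty)$ have entries in their linear span. Then there is a unital representation $\sigma$ of $\Cst(1,e,y_1,\dots,y_t)$, of dimension at most $w$, such that
$$\mathrm{dist}\big(\sigma(u),\mathrm{Cl}_{n,k}(\sigma(e^{(k)}))\big)\geq\eps.$$
\end{thm}
\begin{proof}
Let $j$, $X$, and $W^l$ be as above, and put $w=2m(k_j)R_tC_j$. This bounds the rank of $W^t$.

Let us first choose $\eps$. For given $k$ and $n$, let $T_m$ be the manifold of pairs $(x,q)$, where $x\in X_m$ and $q$ is a projection of rank $k\cdot\rank W^t$ on $W^t_x\otimes\Comp^{4k}$. Under direct sums, the products $T_I$ form a system. The range of $q$ is an additive bundle on it, with a character $\chi(q)$.

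The pairs for which $q$ is $n$-classical form a closed subsystem. By Lemma \ref{acyclic}, its projection onto $X$ is an isomorphism on \v Cech cohomology, and hence so is the section $q=e_0\otimes1$. On this section $\chi(q)=\chi(W^t)^k$. By Lemma \ref{transfer},
\begin{equation}\label{near}
\chi(q)\sim\chi(W^t)^k
\end{equation}
as germs along the subsystem. There are only finitely many $I$, $k$, and $n$. So there is $\eps'>0$ such that \eqref{near} holds on the open subsystem where each projection is at distance less than $\eps'$ from an $n$-classical one.

Choose $\eps>0$ with the following property. If a matrix $u'$ is within $\eps$ of a partial isometry $v'$ with initial projection $p'$, then $u'p'$ has the same rank as $p'$, and its range projection is at distance less than $\eps'$ from $v'v'^*$.

It is enough to consider elements $y_1,\dots,y_t$ which lie in some $A_l$, $l\geq t$, and act smoothly on the bundles $W^l$. Indeed, such elements are dense in $A$, so a general tuple in $A_\infty$ is represented by a bounded sequence of such tuples. Form the matrices $u$ using the same linear combinations. Along a subsequence, the resulting representations have a fixed dimension and converge on the generators. The limit is a representation of $\Cst(1,e,y_1,\dots,y_t)$, and it satisfies the same inequality.

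Suppose then that the conclusion fails for such a tuple in $A_l$. Put $Z=Z_{t+1}\times\cdots\times Z_l$. For $t\leq i\leq l$, let $S^i_I\subseteq X_I\times Z$ be the closed set where all the subspaces $W^i\subseteq\cdots\subseteq W^l$ are invariant under $y_1,\dots,y_t$. The action respects direct sums, so these sets form subsystems
$$S^t\subseteq S^{t+1}\subseteq\cdots\subseteq S^l=X\times Z,\qquad S^i_\emptyset=Z.$$

At each point of $S^t$, the fibre of $W^t$ is a representation of $\Cst(1,e,y_1,\dots,y_t)$ of dimension at most $w$. Compress $ue^{(k)}$ to $W^t\otimes\Comp^{4k}$, and let $q$ be the range projection of the result. Near $S^t$, the projection $q$ is smooth, respects direct sums, and is at distance less than $\eps'$ from an $n$-classical one. The polar decomposition identifies its range additively with the range of $e^{(k)}$. Pulling back \eqref{near}, one has
$$\chi(e^{(k)})\sim\chi(W^t)^k=a^{2kR_tC_j}\quad\textrm{in }\Omega(S^t).$$

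By \eqref{two}, the rank of $e$ in a finite dimensional representation of $A_0$ is the dimension of the representation. So on $W^t\otimes\Comp^{4k}$ the projection $e^{(k)}$ acts as a projection over $U$ which is equivalent to $e_j\oplus1_{(kR_t-1)C_j}$. Multiply the last equivalence by $a^{2K_j+1}$ and use \eqref{equiv}. With $k'=2(kR_tC_j+K_j)+1\leq k_j$, one obtains
\begin{equation}\label{on-zero}
a^{k'}\sim a^{k'-1}b\quad\textrm{in }\Omega(S^t).
\end{equation}

It remains to pass from $S^t$ to $X$. Let $\varpi_i$ be the first Chern form of $L_i$. For $i>t$, the set $S_I^{i-1}$ is the zero set in $S_I^i$ of a section of $H\otimes L_i$, where
$$H=\mathrm{End}(W^{i-1})\otimes\Comp^{tr_i}.$$
The section consists of the off-diagonal blocks of $y_1,\dots,y_t$. So the Euler class of $H\otimes L_i$ annihilates $\check{\mathrm H}^*(S^i_I,S^{i-1}_I)$.

This Euler class is a monic polynomial of degree $\rank H$ in $\varpi_i$, with coefficients in the cohomology of $X_I\times Z_{t+1}\times\cdots\times Z_{i-1}$. The quotient of the polynomial ring by it is spanned over these coefficients by the powers of $\varpi_i$ below $\rank H$. For reasons of degree, the Euler class therefore divides $\varpi_i^M$ whenever $M$ is at least $\rank H$ plus the dimension of that space.

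Give the complexes $\cK$ the differential $D'=D_{a^{k'},\,a^{k'-1}b}$. The restriction map
$$\cK(\Omega(S^i))\to\cK(\Omega(S^{i-1}))$$
is surjective. Its kernel $\mathcal N$ has no component at $\emptyset$. It is filtered by the non-empty compositions, of which there are fewer than $2^{m(k_j)}$, and the graded pieces have cohomology $\check{\mathrm H}^*(S^i_I,S^{i-1}_I)[z]$. By \eqref{large}, the form $\varpi_i^{d_i}$ annihilates the cohomology of $\mathcal N$.

Consequently, if $\mu$ is a cocycle on $S^{i-1}$, then $\varpi_i^{d_i}\mu$ extends to a cocycle on $S^i$. Indeed, take any extension $\tilde\mu$ of $\mu$, write $\varpi_i^{d_i}D'\tilde\mu=D'\rho$ with $\rho\in\mathcal N$, and take $\varpi_i^{d_i}\tilde\mu-\rho$. Starting with a gauge for \eqref{on-zero}, one arrives at a cocycle on $X\times Z$ whose component at $\emptyset$ is
$$\varpi_{t+1}^{d_{t+1}}\cdots\varpi_l^{d_l}.$$
Both characters are pulled back from $X$, so integration over $Z$ commutes with $D'$. The integral of this cocycle is a gauge from $a^{k'}$ to $a^{k'-1}b$ on $X$. This contradicts Corollary \ref{finite}.
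\end{proof}

\section{Local approximation and shape}

Recall that a C*-algebra has \emph{locally finite nuclear dimension} if each finite subset is approximately contained, to any tolerance, in a sub-C*-algebra of finite nuclear dimension. Every locally ASH algebra has this property (see \cite{ENST}). Let us also denote by $\xi$ its image in $\Kzero(A_\infty)$.

\begin{thm}\label{main}
The C*-algebra $A$ is simple, separable, and unital, has a unique tracial state, and is an inductive limit of C*-algebras whose irreducible representations are all finite dimensional. The element $\xi\in\Kzero(A)$ has order two. If $B$ is a C*-algebra of locally finite nuclear dimension and $\phi:B\to A_\infty\otimes\Cpt$ is a homomorphism, then $\phi_*(\beta)\neq\xi$ for every torsion element $\beta\in\Kzero(B)$.
\end{thm}
\begin{proof}
The first statement was proved in Section 5. One has $2\xi=0$ by \eqref{two}, and the last statement, with $\beta=0$, will show that $\xi\neq0$.

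Suppose that $n\beta=0$, with $n\geq2$, and that $\phi_*(\beta)=\xi$. The class $\beta$ and the relation $n\beta=0$ are given by finitely many elements satisfying stable relations. So one may assume that $B$ has finite nuclear dimension. By the permanence properties in Section 2 of \cite{WZ}, one may also assume that $B$ is separable and that $\phi$ is an inclusion.

Let $h$ be strictly positive in $B$. By continuity of $\Kzero$, one may replace $B$ by the hereditary subalgebra generated by $(h-\theta)_+$, for some $\theta>0$. There are $m$ and $x\in A_\infty\otimes\Cpt$ with $x^*x=(h-\theta)_+$ and $xx^*\in\M_m(A_\infty)$. Conjugation by the polar part of $x$ does not change the map on $\Kzero$. After adjoining the unit, one may thus assume that $B$ is a unital sub-C*-algebra of $\M_m(A_\infty)$, of finite nuclear dimension $d$.

Write $\beta=[p]-k[1_B]$, with $p\in\M_L(B)$ and $k>3d$. Then $[p]=[e^{(km)}]$ in $\Kzero(A_\infty)$. After adding copies of $1_B$ to $p$, and increasing $k$ and $L$ accordingly, there is a matrix $v$ over $A_\infty$ with
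$$v^*v=e^{(km)},\qquad vv^*=p.$$
Choose $t\geq\max\{km,n\}$ to be at least twice the total number of entries over $A_\infty$ of the following: $p$, $v$, a $4k\times L$ matrix over $B$, an element of $\M_{4km}(A_\infty)$, and $2d+2$ elements of $B$. Let $w$ and $\eps$ be given by Theorem \ref{obstruction} for this $t$.

Apply Theorem \ref{exist}, with $mw$ and $\eps$, to obtain $u_0$ and $b_1,\dots,b_{2d+2}$. Put $u=u_0v$. Let $y_1,\dots,y_t$ include the real and imaginary parts of the entries of $p$, $v$, $u_0$, $u$, and the $b_i$. Let $\sigma$ be the representation given by Theorem \ref{obstruction}, with $km$ in place of $k$.

The $m$-th amplification of $\sigma$ restricts to a unital representation of $\Cst(1_B,p,u_0,b_1,\dots,b_{2d+2})$ of dimension at most $mw$. So $\|\sigma(u_0)-v'\|<\eps$ for some partial isometry $v'$ from $\sigma(p)$ to an $n$-classical projection. Then $v'\sigma(v)\in\mathrm{Cl}_{n,km}(\sigma(e^{(km)}))$ and $\|\sigma(u)-v'\sigma(v)\|<\eps$, a contradiction.
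\end{proof}

\begin{cor}
No homomorphism from a C*-algebra of locally finite nuclear dimension to $A\otimes\Cpt$ induces an isomorphism on $\Kzero$. Neither the simple algebra $A$ nor the type I algebra $A_0$ has locally finite nuclear dimension. In particular, neither is locally ASH.
\end{cor}
\begin{proof}
Under an isomorphism, the preimage of $\xi$ would have order two. For the second statement, apply Theorem \ref{main} to the inclusions of $A$ and $A_0$, using \eqref{two}.
\end{proof}

Two separable C*-algebras are shape equivalent if and only if they are isomorphic in the homotopy category of asymptotic morphisms (\cite{Dad-shape}). This holds in particular if they are homotopy equivalent.

\begin{cor}\label{shape}
Let $B$ be a separable C*-algebra of locally finite nuclear dimension. There are no asymptotic morphisms $\alpha:A\otimes\Cpt\to B$ and $\gamma:B\to A\otimes\Cpt$ with $\gamma_*\alpha_*(\xi)=\xi$. In particular, $A$ is not stably shape equivalent to any ASH algebra.
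\end{cor}
\begin{proof}
Suppose that there are. For some $K$, the projections $e\oplus e\oplus1_K$ and $1_{K+2}$ are equivalent over $A$. Transporting this by $\alpha$, one obtains projections $e'$ and $f'$ over $B$, in place of $e$ and $1$, which satisfy the same relation. Let $B'$ be the corner of a matrix algebra over $B$ with unit $g=e'\oplus f'$. It has locally finite nuclear dimension, and $\beta=[e']-[f']$ satisfies $2\beta=0$ in $\Kzero(B')$.

The path $\gamma_s(g)$ is asymptotic to a continuous path of projections. After conjugating by a continuous path of unitaries, one may assume that it tends to a fixed projection in some $\M_m(A)$. Restriction to integer times then gives a homomorphism $B'\to\M_m(A_\infty)$. The images of $e'$ and $f'$ come from continuous paths of projections in $\M_m(A)$, so they are equivalent to constant sequences. Hence $\beta$ is taken to $\gamma_*\alpha_*(\xi)=\xi$, contrary to Theorem \ref{main}.
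\end{proof}

\begin{rem}
The hypotheses in these statements are needed. The class $\xi=[e]-[1]$ is the image of a non-torsion class of $\Comp\oplus\Comp$. By \cite{DL}, it is also the image of a torsion class under an asymptotic morphism $I_2\to A\otimes\Cpt$; Theorem \ref{main} shows that such an asymptotic morphism cannot stay in a fixed matrix algebra over $A$. The obstruction disappears on tensoring with the Jiang-Su algebra, since the tensor product is ASH by classification. The argument uses torsion in an essential way, and gives no information on simple inductive limits of type I algebras with torsion free $\Kzero$-group.
\end{rem}

\end{document}
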